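\documentclass[preprint,aps]{revtex4}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem*{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\rf}{\rho_{\rm F}}
\newcommand{\eps}{\epsilon}

\begin{document}

\title{The $\pm J$ spin glass with a ferromagnetic bias on the Bethe lattice:
exact location of the ferromagnetic boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the bias at which the spin glass phase of the $\pm J$ model ends on a
random regular graph of connectivity $k+1$. For connectivity 3 and for every
even connectivity from 4 on, and at every temperature $0<T\le T_c$, we prove
that the free energy equals that of the unbiased model if and only if the mean
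coupling $\rho\ge0$ is at most $1/\sqrt{k}$. The uniform susceptibility
diverges at this point. The boundary is thus vertical. For connectivity 3 its
$T\to0$ limit is $1/\sqrt2=0.7071\ldots$, to be compared with the
zero-temperature estimates $3/4$ (replica symmetry) and $0.715$ (one step of
replica symmetry breaking). No pattern of symmetry breaking is assumed. We
show that the M\'ezard--Parisi solution of the unbiased model is unique, obeys
correlation inequalities and is marginally stable.
\end{abstract}

\maketitle

\section{Introduction}

A small excess of ferromagnetic bonds leaves the free energy of a mean-field
spin glass unchanged. A larger one produces ferromagnetic order. The
threshold $\rf$ between the two regimes is hard to compute, because it lies
inside the region of replica symmetry breaking (RSB).

Gauge symmetry forbids ferromagnetic order at biases below that of the
multicritical point, and Nishimori proposed that the boundary runs vertically
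down from this point \cite{Nishimori}. For the Sherrington--Kirkpatrick (SK)
model, Toulouse had deduced a vertical line from the marginality of the Parisi
solution \cite{Toulouse}. This was recently proved for $T>0$ by Pei
\cite{Pei}, using Lopatto's theorem on the Parisi measure \cite{Lopatto}. Pei
also gives models where the line is not vertical.

On the Bethe lattice of connectivity $k+1$ the multicritical bias is
$1/\sqrt k$. The replica symmetric (RS) boundary bends towards larger bias on
cooling \cite{Carlson}, and for $k=2$ it ends at $3/4$ if the cavity fields
are integers \cite{Kwon,CKR}. Castellani, Krzakala and Ricci-Tersenghi
\cite{CKR} solved the one-step (1RSB) cavity equations \cite{MP} numerically
at $T=0$ and obtained $\rf\simeq0.715$. For general $k$ they computed the RS
value, which behaves as $\sqrt{\pi/2k}$. The phase diagram at $T>0$ was
studied numerically in Ref.~\cite{Matsuda}.

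The exact solution is expected to need infinitely many RSB steps, and its
marginal stability has been conjectured \cite{Parisi}. The M\'ezard--Parisi
formula is now a theorem for Poisson graphs \cite{Formula}, and Panchenko has
proved the underlying ansatz in general \cite{Ansatz}. These results do not
describe the optimal order parameter. The SK arguments, for their part, rest
on the Parisi differential equation, which is not available here.

We address the following questions. Does $\rf$ go down all the way to
$1/\sqrt k$ when RSB is treated exactly? What replaces Toulouse's identity at
finite connectivity? Is the instability of the cavity equations a true
transition of the model?

Section~\ref{sec:model} states the result and sets up the cavity method.
Section~\ref{sec:null} analyzes the unbiased model, and Sec.~\ref{sec:bias}
switches on the bias. Section~\ref{sec:end} returns to the questions and lists
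what is left open.

\section{The model and the cavity method with any number of RSB steps}
\label{sec:model}

Take $N$ sites with $d=k+1$ half-edges each and pair the half-edges uniformly
at random, leaving one over if $dN$ is odd. The couplings $J_{ij}=\pm1$ are
independent with mean $\rho\in[0,1]$. With $t=\tanh\beta$, define
\begin{equation}
f_N(\rho,h)=\frac1N\,\E\log\Big[2^{-N}\sum_{\sigma}e^{h\sum_i\sigma_i}
\prod_{\langle ij\rangle}(1+tJ_{ij}\sigma_i\sigma_j)\Big].
\end{equation}
Up to a constant this is $-\beta$ times the free energy per spin. The
temperatures $0<T\le T_c$ correspond to $k^{-1/2}\le t<1$.

\begin{theorem}
Let $d=3$, or let $d\ge4$ be even. Let $k^{-1/2}\le t<1$ and
$\rf=1/\sqrt k$. There are constants $f_0$ and $c>0$ such that:
\begin{itemize}
\item[(i)] $f_N(\rho,0)\to f_0$ for $0\le\rho\le\rf$;
\item[(ii)] $\liminf_N f_N(\rho,0)>f_0$ for $\rf<\rho\le1$;
\item[(iii)] for $\rho<\rf$, every subsequential limit $f$ of $f_N$ satisfies
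\[
\liminf_{h\to0}\frac{f(\rho,h)-f_0}{h^2}\ge\frac{c\,\rho}{\rf-\rho}.
\]
\end{itemize}
\end{theorem}

The independence of $\rho$ in (i) is the known half. The new statements are
(ii) and (iii). Below, $C$ and $c$ are positive constants that depend only on
$k$ and $\beta$, unless a further dependence is indicated.

\subsection{Cavity messages}

It is convenient to write the M\'ezard--Parisi distributions of distributions
as small spin systems with several temperatures. A \emph{system} $a$ is a real
function $H_a$ of finitely many Ising variables. Each variable has a
\emph{level} $x\in(0,1]$, its Parisi parameter. One variable of level 1 is the
\emph{root}. The \emph{value} $L(a)$ is obtained by eliminating the root, and
then the other variables in order of decreasing level, by the rule
\[
H\mapsto x^{-1}\log\tfrac12\textstyle\sum_{z=\pm1}e^{xH}.
\]
The order among equal levels is immaterial. The weights $e^{xH}$ give the
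conditional law of each variable given those not yet eliminated, and hence a
joint law $P_a$. Given all the other variables, the root has mean
$m_a=\tanh u_a$. We put $\cM(a)=\E\,m_a$. The levels, $P_a$ and $m_a$
determine $H_a$ up to a constant. Whenever we move levels, we keep $P_a$ and
$m_a$ fixed.

For random variables $z_1,\dots,z_r$ with levels
$0\le x_1\le\dots\le x_r\le1$, let $\E_j$ be the mean given the first $j$ of
them. The \emph{nested mean} of a function $X$ is $\cE[X]=X_0$, where
\[
X_r=X,\qquad X_{j-1}=x_j^{-1}\log\E_{j-1}e^{x_jX_j},
\]
and level 0 stands for an ordinary average. The \emph{tilted} mean $\tilde\E$
has density $\exp\sum_jx_j(X_j-X_{j-1})$. Adding $X$ to $H_a$ adds $\cE[X]$ to
$L(a)$ and tilts $P_a$. Summation by parts bounds the density, and its
conditional versions, above and below in terms of the oscillation of $X$.

\begin{lemma}\label{l:nested}
With constants depending only on the oscillation of $X$:
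\begin{itemize}
\item[(a)] $0\le\cE[X]-\E X\le C\Var X$.
\item[(b)] The derivatives of $\cE$ in the directions $Y,Y'$ satisfy
$\partial_Y\cE=\tilde\E Y$ and
$|\partial_Y\partial_{Y'}\cE|\le C\max_j\E\big[\E_j|Y|\;\E_j|Y'|\big]$.
\item[(c)] If the levels move linearly, with speeds at most $\eps$ and without
crossing, the first two derivatives of $\cE[X]$ are bounded by $C\eps$ and
$C\eps^2$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (a) follows from $\E X\le\cE[X]\le\log\E e^X$. In (b), the second
derivative is $\sum_jx_j\tilde\E[Y_jY_j'-Y_{j-1}Y'_{j-1}]$ with
$Y_j=\tilde\E_jY$, and we sum by parts. For (c), let $v_j=\Var_{j-1}X_j$.
Since $\E_{j-1}e^{2X_j}-e^{2X_{j-1}}\ge cv_j$, the sums
$\tilde\E_i\sum_{j>i}v_j$ are bounded. Differentiation gives
\[
\dot X_{j-1}=\tilde\E_{j-1}\dot X_j+O(\eps v_j),\qquad
\ddot X_{j-1}=\tilde\E_{j-1}\ddot X_j
+O\big(\widetilde{\Var}_{j-1}\dot X_j+\eps^2v_j\big).
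\]
The first relation yields $|\dot X_j|\le C\eps$. Telescoping
$\tilde\E\dot X_j^2$ then gives
$\tilde\E\sum_j\widetilde{\Var}_{j-1}\dot X_j\le C\eps^2$, which bounds
$\ddot X_0$.
\end{proof}

We need three operations. The system $\bar a$ is $a$ with all variables
flipped. The product $a*b$ identifies the two roots and adds the two
functions, so that, under $P_a\otimes P_b$,
\begin{equation}\label{prod}
L(a*b)=L(a)+L(b)+\cE[\log(1+m_am_b)].
\end{equation}
The system $S_\theta a$ has a new root, joined to the old one by the weight
$1+\theta\sigma\sigma'$. This amounts to replacing $m_a$ by $\theta m_a$. Thus
$S=S_{\sqrt t}$ represents half an edge. We write $e_h$ for the single spin
with $H=h\sigma$. All operations, as well as $L$ and $\cM$, are extended
linearly to formal combinations of systems.

\subsection{A scalar product for messages}

For combinations $\mu,\nu$ whose coefficients sum to zero, define
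\begin{equation}
(\mu,\nu)=-L(\bar\mu*\nu).
\end{equation}
Additive constants in the functions $H$ drop out. The positivity of this form
is the property behind the interpolation bounds of Refs.~\cite{FLT,LO}.

\begin{lemma}\label{l:hilbert}
The form is positive semidefinite. On the resulting Hilbert space $\cH$, the
maps $S_\theta$ and $\mu\mapsto b*\mu$ are contractions, with adjoints
$S_\theta$ and $\mu\mapsto\bar b*\mu$.
\end{lemma}

\begin{proof}
Add dummy variables so that all systems involved have the same levels. After
the root of $\bar a*b$ is summed, the weight is a kernel with positive entries
of the form $ww'(1-q)$, where $w,w'>0$ refer to the two sides and $q$ is
positive semidefinite. Such a kernel has $|q|<1$. This form survives averaging
over one variable on each side. It also survives taking a power
$\alpha\in(0,1]$, because $1-(1-q)^\alpha$ has nonnegative Taylor coefficients
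(compare Ref.~\cite{Bapat}). Hence $-L(\bar a*b)$ is a positive multiple of
$\sum_nq^n/n$, plus terms that depend on one side only.

The adjoints are read off the definition. Let $O$ be one of the maps and
$\mu$ a finite combination. By Eq.~(\ref{prod}), $(\mu,(O^*O)^n\mu)$ is
bounded in $n$. Repeated use of the Cauchy--Schwarz inequality gives
$\|O\mu\|^2\le\|\mu\|^{2-2/n}(\mu,(O^*O)^n\mu)^{1/n}$ for $n=2^j$. Let
$j\to\infty$.
\end{proof}

We identify a system $a$ with the vector $a-e_0$. Its norm is bounded in terms
of $\sup|u_a|$. From Eq.~(\ref{prod}), $(e_h-e_0)/h$ converges as $h\to0$ to a
unit vector $v$, and
\begin{equation}
\cM(a)=(v,a),\qquad Sv=\sqrt t\,v .
\end{equation}

A \emph{message} is a system of the form $Sa$, normalized to have value 0. It
sits at the middle of an edge. A \emph{law} $\pi$ is a finitely supported
probability distribution of messages. The choice of the message can be
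regarded as a variable of level 0. A \emph{tree value} is the value of a
finite tree of bounded degree with messages as inputs. As a function of one
input $a$ it equals ${\rm const}-(b,a)$, where $\|b\|\le C$ whatever the size
of the tree. In particular it is Lipschitz in the law of each input.

\subsection{Self-consistency equation and free energy}

Write $\pi^e,\pi^o=(\pi\pm\bar\pi)/2$, and call $\pi$ \emph{even} if
$\pi^o=0$. A random sign turns $\pi$ into $\pi_\rho=\pi^e+\rho\pi^o$. The
cavity map, the Bethe functional and the magnetization are
\begin{align}
R_{\rho,h}\pi&=S\big(e_h*(S\pi_\rho)^{*k}\big),\\
B_{\rho,h}(\pi)&=L\big(e_h*(S\pi_\rho)^{*d}\big)-\tfrac d2L(\pi*\pi_\rho),\\
m_{\rho,h}(\pi)&=\cM\big(e_h*(S\pi_\rho)^{*d}\big),
\end{align}
with the outputs of $R$ normalized. We omit the subscripts when $\rho=h=0$,
and set
\[
f_0=\inf\{B(\pi):\ \pi\text{ even}\}.
\]
The infimum runs over any number of RSB steps.

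Expand in the small factors $\pi^o$ and $e_h-e_0$. By Lemma~\ref{l:hilbert}, a
term of $B_{\rho,h}$ with at least two of them is bounded by a constant times
the product of two of their norms. By symmetry, a term with only one is zero
or $O(h^2)$. Hence
\begin{equation}\label{small}
|B_{\rho,h}(\pi)-B(\pi^e)|\le C(\|\pi^o\|^2+h^2),\qquad
|m_{\rho,h}(\pi)|\le C(\|\pi^o\|+|h|).
\end{equation}

\subsection{Link with the finite system}

We use two results from the literature. The first is the interpolation bound
for prescribed degrees \cite{FLT,LO}. It states that
$\limsup_Nf_N(0,0)\le B(\pi)$ for every even law $\pi$.

The second is Theorem 1.1 of Ref.~\cite{Ansatz}. Consider a spin array
$(\sigma_i^l)$, exchangeable separately in the sites $i$ and in the replicas
$l$. Suppose that it obeys the Franz--De Sanctis identities
\begin{equation}\label{fds}
\E\frac{\langle G\,\varphi(\sigma_I^1)\prod_{l\le n}e^{\theta(\sigma_I^l)}\rangle}
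{\langle e^{\theta(\sigma_I)}\rangle^n}
=\E\langle G\rangle\;
\E\frac{\langle\varphi(\sigma_I)e^{\theta(\sigma_I)}\rangle}
{\langle e^{\theta(\sigma_I)}\rangle}
\end{equation}
for all finite sets $I$, all $\varphi$ and $\theta$, and all functions $G$ of
$n$ replicas on finitely many other sites. Then its distribution is a weak
limit of those of finite-step M\'ezard--Parisi trials. A trial consists of a
Ruelle cascade and of hierarchical magnetizations drawn independently at each
site.

Adding a site changes $Nf_N$ by $O(1)$. Every subsequence therefore has a
further subsequence along which
\[
f_{\lfloor e^{-\tau}N\rfloor}(\rho,h)\to f_0+g(\tau,\rho,h)
\qquad(\tau\ge0,\ \ 0\le\rho,h\le1),
\]
with $g$ bounded and Lipschitz. Fix such a $g$. The next lemma adapts the
standard cavity computation \cite{ASS,CP}.

\begin{lemma}\label{l:cavity}
At almost every $(\tau,\rho,h)$ there are random laws $\pi_n$ with
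\begin{gather*}
\E\|R_{\rho,h}\pi_n-\pi_n\|^2\to0,\qquad
\E B_{\rho,h}(\pi_n)\to f_0+g-\partial_\tau g,\\
\tfrac d2\E\|\pi_n^o\|^2\to\partial_\rho g,\qquad
\E\,m_{\rho,h}(\pi_n)\to\partial_hg .
\end{gather*}
\end{lemma}

\begin{proof}
Keep only $M$ edges, so that of order $N^{7/8}$ half-edges are free. Enumerate
the boxes $Q_p$ with rational corners in the spaces of functions of finitely
many spins, and draw $\theta_p$ uniformly in $Q_p$. Add to the exponent of the
Boltzmann weight a Poisson number, of mean $c_pN^{3/4}$, of copies of
$\theta_p$. Each copy acts on the spins at randomly chosen free half-edges.
The $c_p>0$ decrease fast enough for all sums over $p$ to converge. Then
$F(N,M)=\E\log Z$ equals $Nf_N+o(N)$.

The function $\log Z$ is convex in $\theta_p$, has fluctuations $O(N^{1/2})$,
and has mean slope $O(N^{3/4})$. By the usual convexity argument \cite{Book},
the sum of any $\varphi$ over the copies of $\theta_p$ has thermal and
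disorder fluctuations $o(N^{3/4})$, on average over $\theta$. Multiplying by
$G$ and integrating by parts in the Poisson variable gives Eq.~(\ref{fds})
with $\theta=\theta_p$, up to $o(1)$. The $\theta_p$ are dense. So, with
probability $1-o(1)$ over $\theta$, the array of spins at random free
half-edges is within $o(1)$ of a trial.

Discretize this trial and apply $S$, to get a law $\pi$. Cascade averages of
logarithms are nested means \cite{Book}. Therefore attaching a fixed tree to
random free half-edges changes $\E\log Z$ by its tree value with inputs $\pi$,
up to $o(1)$.

Changing $O(1)$ free half-edges affects the perturbation with probability
$O(N^{-1/8})$. With probability $1-o(1)$, a random site has no loop and no
free half-edge, and the site of a random free half-edge has no loop and no
other free one. Deleting such a site, or a random edge, leaves a uniform
partial pairing. Up to $o(1)$, we obtain
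\begin{align*}
F(N,M+1)-F(N,M)&=\E L(\pi*\pi_\rho),\\
F(N+1,M+d)-F(N,M)&=\E L(e_h*(S\pi_\rho)^{*d}),\\
N^{-1}\partial_\rho F(N,M+1)&=\tfrac d2\E\|\pi^o\|^2,\\
N^{-1}\partial_hF(N+1,M+d)&=\E\,m_{\rho,h}(\pi).
\end{align*}
Next let $\kappa_j=-\E\log\langle1-t\sigma\sigma'\rangle$ for the spins at two
random free half-edges, in the ensemble $(N+j,M+jk)$. Deleting the sites of
$j$ of them shows that $\kappa_0,\kappa_1,\kappa_2$ are, up to $o(1)$, the
means of $\|\pi\|^2$, $(R_{\rho,h}\pi,\pi)$ and $\|R_{\rho,h}\pi\|^2$. Thus
\[
\E\|R_{\rho,h}\pi-\pi\|^2=\kappa_2-2\kappa_1+\kappa_0+o(1).
\]

Now average over the size, $\rho$ and $h$ in a small macroscopic box, and over
the number of free half-edges in a window of width $N^{7/8}$. Bounded shifts
of $(N,M)$ change the averages of bounded quantities by $o(1)$. So the last
expression averages to $o(1)$. The average of $B_{\rho,h}$ becomes that of
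$[F(N+2,M+d)-F(N,M)]/2$, which telescopes. Let $N\to\infty$ and then shrink
the box to a Lebesgue point of $\nabla g$.
\end{proof}

Since $B_{\rho,h}\ge f_0-C(\rho+h)$, the lemma gives
$g-\partial_\tau g\ge-C(\rho+h)$. As $g$ is bounded, $g\ge-C(\rho+h)$.
Together with the interpolation bound this shows that
\begin{equation}\label{null}
f_N(0,0)\to f_0 .
\end{equation}

\section{The unbiased case ($\rho=0$)}
\label{sec:null}

In this section all laws are even. The linearization of $R$ at $\pi$ is
$kA_\pi$, where
\[
A_\pi\mu=S\big((S\pi)^{*(k-1)}*S\mu\big)
\]
is a self-adjoint contraction on $\cH$. We shall show that at the optimum its
norm is at least $1/\sqrt k$.

\subsection{Uniqueness of the solution}

Given two laws, put $\Delta=\pi_1-\pi_0$, $\pi_s=\pi_0+s\Delta$,
$\gamma_s=R\pi_s-\pi_s$ and $p(s)=B(\pi_s)$. This is a polynomial with bounded
coefficients, and
\begin{equation}\label{deriv}
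p'(s)=-d\,(\gamma_s,\Delta),\qquad
p''(s)=d\,\big(\Delta,(1-kA_{\pi_s})\Delta\big)\le d^2\|\Delta\|^2 .
\end{equation}
Taking $\pi_1=R\pi_0$ and $s=1/d$ gives
\begin{equation}\label{resid}
\|R\pi-\pi\|^2\le2\,[B(\pi)-\inf B].
\end{equation}
Here the infimum may be restricted to any convex class of laws that contains
$\pi$ and is preserved by $R$.

\begin{lemma}\label{l:four}
If $d=3$ or $d$ is even, then $p''''\le0$ on $[0,1]$, and
\begin{equation}\label{star}
B(\pi_1)-B(\pi_0)\ge\frac d6\big(\Delta,(1-kA_{\pi_0})\Delta\big)
-\frac d3\,(2\gamma_0+\gamma_1,\Delta).
\end{equation}
\end{lemma}

\begin{proof}
For $d=3$ the polynomial is cubic. For even $d$, split the edges at a site
into two equal groups. This gives
\[
p''''(s)=-d(d-1)(d-2)(d-3)\,\big\|(S\Delta)^{*2}*(S\pi_s)^{*(d/2-2)}\big\|^2 .
\]
Integration by parts gives
\[
p(1)-p(0)=\tfrac23p'(0)+\tfrac13p'(1)+\tfrac16p''(0)
-\tfrac16\int_0^1s(1-s)^2p''''(s)\,ds ,
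\]
and we insert Eq.~(\ref{deriv}).
\end{proof}

This is the only place where the restriction on $d$ enters.

\begin{lemma}\label{l:unique}
All sequences of laws with $B(\pi_n)\to f_0$ converge in $\cH$ to the same
vector $\pi^*$.
\end{lemma}

\begin{proof}
Let $\pi_0$ and $\pi_1$ run along two such sequences. It is enough to show
that $\Delta\to0$. At both ends of $[0,1]$ we have $p\to f_0$ and, by
Eq.~(\ref{resid}), $p'\to0$. Since $p''''\le0$, $p$ lies below its cubic
Hermite interpolant. So $p(s)\to f_0$, and therefore $\gamma_s\to0$, for every
$s$. The coefficients of $s$ and $s^2$ in the polynomial $\gamma_s$ give
\[
kA_{\pi_0}\Delta-\Delta\to0,\qquad S\nu\to0,\qquad
\text{where }\nu=(S\Delta)^{*2}*(S\pi_0)^{*(k-2)} .
\]
The systems in $\nu$ have $|m|\le\tanh k\beta$. Choose $\theta=t^{1/(2j)}$
larger than this bound, with $j$ an integer. Then $\nu=S_\theta\nu'$ with
$\|\nu'\|\le C$, and $S\nu=S_\theta^{j+1}\nu'$. H\"older's inequality for the
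spectral measure gives $\|\nu\|\le C\|S\nu\|^{1/(j+1)}\to0$. For any fixed
$h$,
\[
(\Delta,A_{\pi_0}\Delta)=-L(\nu*S\pi_0)=(\nu,S\pi_0-e_h)-L(\nu*e_h).
\]
The first term tends to zero. A large field pins the root and makes the value
additive in the inputs, up to $O(e^{-2h})$. An additive function vanishes on
$\nu$, so the second term is $O(e^{-2h})$. Hence
$(\Delta,A_{\pi_0}\Delta)\to0$, and so $\Delta\to0$.
\end{proof}

The product is commutative, and multiplication by a fixed finite combination
is a bounded operator. Hence, whenever $\pi_n\to\pi^*$, the operators
$A_{\pi_n}$ converge strongly, and the vectors $S((S\pi_n)^{*k}*v)$ converge.
The limits do not depend on the sequence. We call them $A$ and $v'$, and put
\[
\Lambda=\|A\|.
\]
Also $R\pi_n\to\pi^*$, by Eq.~(\ref{resid}) and the continuity of $B$.

\subsection{Ferromagnetic messages}

Call a system \emph{ferromagnetic} if its function is supermodular, that is,
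if all mixed second differences in two distinct variables are nonnegative.
This class is preserved by flips, products, $S$, and the freezing of
variables. Supermodularity is also preserved when a variable is eliminated, at
any level \cite{KR}. General RSB messages have no such monotonicity, but
nothing is lost by imposing it.

\begin{lemma}\label{l:ferro}
Ferromagnetic systems span a dense subspace of $\cH$. Moreover, $\pi^*$ is a
limit of laws of ferromagnetic messages.
\end{lemma}

\begin{proof}
Given $a$, let $a_\theta$ have the function $H_a+\theta\sum_{i<j}z_iz_j$, the
root included. It is ferromagnetic for large $\theta$. The kernel
$(a_\theta,a_{\theta'})$ is jointly real analytic, so $\theta\mapsto a_\theta$
is a real analytic curve in $\cH$. A vector orthogonal to the curve for large
$\theta$ is then orthogonal to $a_0=a$. This proves density.

Let $\pi_n$ be a minimizing sequence for $B$ among ferromagnetic laws, and
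write $A_n=A_{\pi_n}$. By Eq.~(\ref{resid}), $R\pi_n-\pi_n\to0$. Minimality
and Eq.~(\ref{deriv}) then give
$(\nu-\pi_n,(1-kA_n)(\nu-\pi_n))\ge-o(1)$, uniformly over ferromagnetic laws
$\nu$. For fixed $j$, the vector $2^{-j}(1+A_n)^j(\nu-\pi_n)$ equals
$\nu'-\pi_n+o(1)$ for another ferromagnetic law $\nu'$. So any limit $\zeta$
of the spectral measures of $\nu-\pi_n$ satisfies
\[
\int_{-1}^1(1-k\lambda)(1+\lambda)^{2j}\,d\zeta(\lambda)\ge0
\qquad\text{for all }j.
\]
It follows that $\zeta$ has no mass above $1/k$, that is,
$(kA_n-1)_+(\nu-\pi_n)\to0$. By linearity and density this extends to every
fixed law $\nu$. Apply Eq.~(\ref{star}) with $\pi_0=\pi_n$ and $\pi_1=\nu$:
\[
B(\nu)\ge\lim_nB(\pi_n)-C\|R\nu-\nu\| .
\]
Letting $B(\nu)\to f_0$ gives $B(\pi_n)\to f_0$, and Lemma~\ref{l:unique}
applies.
\end{proof}

A \emph{chain} is a product $\Gamma$ of maps $\Gamma_b:\mu\mapsto S(b*S\mu)$,
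where each $b$ is ferromagnetic and $|u_b|\le k\beta$. Its end-to-end response
is $\chi(\Gamma)=(v,\Gamma v)$.

\begin{lemma}\label{l:chain}
Uniformly in the length, $\|\Gamma\|\le C\chi(\Gamma)$ and
$\chi(\Gamma\Gamma_b)\ge c\,\chi(\Gamma)$.
\end{lemma}

\begin{proof}
Call $a,a'$ an \emph{ordered pair} if $a$ is ferromagnetic and $a'$ is
obtained by adding a positive field on one variable. The conditional law of
each variable is increasing in this field and in the earlier variables.
Generate both systems, in order of increasing level, from the same uniform
random numbers. Then all variables are ordered, $m_a\le m_{a'}$, and
\[
\E|m_{a'}-m_a|=\cM(a')-\cM(a).
\]
Nested means can be computed on this common space. For ordered pairs and
ferromagnetic systems with bounded $u$, we claim that
\begin{gather}
c\,\cM(a'-a)\le\cM\big((a'-a)*b\big)\le C\,\cM(a'-a),\label{harnack}\\
|(a'-a,b'-b)|\le C\,\cM(a'-a)\,\cM(b'-b).\label{simon}
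\end{gather}
Indeed, $\cM(a*b)$ is the mean of $\tanh(u_a+u_b)$ under $P_a\otimes P_b$
tilted by $\log(1+m_am_b)$. So Lemma~\ref{l:nested}(b) gives the upper bound
in Eq.~(\ref{harnack}). Conversely, $\cM(a)$ is the mean of $m_a$ under
$P_{a*b}$ tilted by $-\log(1+m_am_b)$. In the coupling of $a*b$ with $a'*b$,
both $u_a$ and $u_b$ increase, so each increment is at most that of their sum.
The same lemma now gives the lower bound. For Eq.~(\ref{simon}), interpolate
$m_a$ and $m_b$ linearly in Eq.~(\ref{prod}), and use Lemma~\ref{l:nested}(b)
and the independence of the two sides.

The response $\chi(\Gamma)$ is a mixed derivative of a value with respect to
fields at the two ends. By Eq.~(\ref{harnack}), attaching a bounded
ferromagnetic system or a bounded field at either end changes it by a bounded
factor. This proves the second claim. For a nonempty chain it also gives
$\cM(\Gamma e_{+\infty}-\Gamma e_{-\infty})\le C\chi(\Gamma)$, since
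$Se_{\pm\infty}$ are bounded fields.

For ferromagnetic $a$, pinning its root shows that $\Gamma a$ is ordered
between $\Gamma e_{-\infty}$ and $\Gamma e_{+\infty}$. By
Lemma~\ref{l:nested}(b), $|(\mu,\Gamma\mu)|\le C_\mu\chi(\Gamma)$ for every
finite combination $\mu$ of ferromagnetic systems. Equation~(\ref{simon})
gives $\chi(\Gamma'\Gamma)\le C\chi(\Gamma')\chi(\Gamma)$, an inequality of
Simon--Lieb type \cite{SL}. The adjoint $\Gamma^*$ is a chain with the same
response. Therefore
\[
(\mu,(\Gamma^*\Gamma)^n\mu)\le C_\mu\,[C\chi(\Gamma)]^{2n}\qquad\text{for all }n.
\]
Such $\mu$ are dense, so the spectral theorem proves the first claim.
\end{proof}

For ferromagnetic $\pi_n\to\pi^*$, the operator $A_{\pi_n}^\ell$ is an average
of chains, and $\Lambda^\ell\le\liminf_n\|A_{\pi_n}^\ell\|$. Also
$S(b*v)=t^{-1/2}\Gamma_bv$. We conclude that
\begin{equation}\label{visible}
c\,\Lambda^\ell\le(v,A^\ell v)\le\Lambda^\ell,\qquad
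(v,A^\ell v')\ge c\,\Lambda^\ell\qquad(\ell\ge0).
\end{equation}
In words, an ordinary magnetic field couples to the slowest mode.

\subsection{Marginal stability}

\begin{lemma}\label{l:marginal}
If $t\ge k^{-1/2}$, then $\Lambda\ge k^{-1/2}$.
\end{lemma}

We assume $k\Lambda^2<1$ and remove the levels of $\pi^*$ one layer at a time,
starting from $x=0$. The first step shows that small fluctuations die out
under the cavity map. The second excludes a jump to large ones. As in the SK
proofs \cite{Lopatto,Pei}, it compares optimality conditions at the two ends
of a gap. The shape property needed for this is Lemma~\ref{l:four}.

\begin{proof}
\emph{Cut} a ferromagnetic law $\pi$ at a level $y<1$. Let $\omega$ consist of
the choice of the message and of its variables of level at most $y$. Let
$a_\omega$ be the normalized ferromagnetic message left when $\omega$ is
frozen. Write $\Sigma$ for the covariance operator of $a_\omega$ in $\cH$, and
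$D=\tr\Sigma\le C$. A tree value with $n$ inputs $\pi$ equals $\cE[X]$, where
$X$ is the value with independent inputs $a_{\omega_i}$. The Efron--Stein
inequality gives
\begin{equation}\label{var}
\Var X\le Cn\|\Sigma\| .
\end{equation}

\medskip\noindent
\emph{Step 1. There is $\delta>0$ with the following property. If
ferromagnetic laws tending to $\pi^*$ can be cut at levels at least $y$ with
$\|\Sigma\|\le\delta$, then $\pi^*$ is a limit of single ferromagnetic
messages with all levels at least $y$.}

Cut $R^\ell\pi$ at the same level as $\pi$, and call the results
$\Sigma',D'$. The frozen output $a^{\rm out}$ is the tree built on $n=k^\ell$
inputs $a_{\omega_i}$. Their joint law is the product law tilted by the value
$X$ of this tree. Let $r\le C_\ell$ be the density, let $\E$ refer to the
product law, and put $Y=\|a^{\rm out}-\E a^{\rm out}\|^2$. Then $D'\le\E[rY]$.

Center $X$ and put $x_0=0$. Summation by parts and $X_j\ge\E_jX$ give
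\[
\log r\le V:=|X|+\sum_{j\ge0}(x_{j+1}-x_j)\,|\E_jX| .
\]
We have $\E V\le2\sqrt{\Var X}$. Changing one $\omega_i$ changes $V$ by at
most a constant $C_0$ that does not depend on $\ell$. So, for any value of
$\omega_i$, the conditional probability of $V>C_0+1$ is at most
$2\sqrt{\Var X}$. By Lemma~\ref{l:hilbert},
$Y\le n\sum_i(\|a_{\omega_i}-\E a_\omega\|^2+D)$. Hence
\[
D'\le e^{C_0+1}\,\E Y+C_\ell\|\Sigma\|^{1/2}D .
\]

Let $\Gamma_i$ be the chain leading from input $i$ to the output. It does not
depend on $\omega_i$. The Efron--Stein inequality in $\cH$ and
Lemma~\ref{l:chain} give
\[
\E Y\le D\sum_i\E\|\Gamma_i\|^2\le CD\sum_i\E\,\chi(\Gamma_i)^2 .
\]
Replacing $v$ by $(e_h-e_0)/h$ approximates $\chi(\Gamma_i)$ uniformly by a
fixed combination of tree values. By Eq.~(\ref{var}) and
Lemma~\ref{l:nested}(a), $\chi(\Gamma_i)\to(v,A^\ell v)$ in mean square as
$\|\Sigma\|+\|\pi-\pi^*\|\to0$. Thus
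$D'\le[C(k\Lambda^2)^\ell+o(1)]D$.

We can therefore fix $\ell$ and $\delta_1>0$ such that $D'\le D/2$ whenever
$\|\Sigma\|$ and $\|\pi-\pi^*\|$ are at most $\delta_1$. The Efron--Stein
inequality for the scalars $(\mu,a^{\rm out})$ also gives
$\|\Sigma'\|\le C_\ell\|\Sigma\|$. If $\delta$ is small enough, the condition
$\|\Sigma\|\le\delta_1$ persists under iteration until $D\le\delta_1$. From
then on it is automatic. Any fixed iterate of our sequence still tends to
$\pi^*$, so a diagonal sequence has $D\to0$. Finally,
$\|\pi-\E a_\omega\|^2\le CD$ by Lemma~\ref{l:nested}(a), so some $a_\omega$
lies within $C\sqrt D$ of $\pi$. This proves Step 1.

\medskip\noindent
\emph{Step 2. Let $\eps$ be small, and let $0\le y\le1-\eps$. If $y>0$,
suppose that $\pi^*$ is a limit of single ferromagnetic messages $a_n$ with
all levels at least $y$. Then $\pi^*$ is such a limit with $y+\eps/2$ in place
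of $y$.}

Take $\pi_n=(a_n+\bar a_n)/2$. If $y=0$, take the sequence of
Lemma~\ref{l:ferro} instead. Give the choice of the message the level $y$. For
$y>0$ this changes tree values by $o(1)$, since $a_n-\bar a_n\to0$. We take
$n$ so large that all such errors, as well as $B(\pi_n)-f_0$ and
$\|\pi_n-\pi^*\|$, are below $\eps^2$.

Let $U$ be uniform in $(0,1)$. Move the levels in $[y,y+U\eps]$ to $y$, and
those in $(y+U\eps,y+\eps]$ to $y+\eps$. Each level has zero mean
displacement. By Lemma~\ref{l:nested}(c), the mean of $B$ is at most
$f_0+C\eps^2$. Since $B\ge f_0$ always, some $U\in[1/2,1)$ produces a law
$\pi_-$ with
\[
B(\pi_-)\le f_0+C\eps^2 .
\]
Let $\omega$, $a_\omega$ and $\Sigma$ now refer to $\pi_-$ cut at $y$. Up to
$O(\sqrt\eps)$, $\Sigma$ is the covariance of $\pi_n$ cut at $y+U\eps$. By
Step 1 it suffices to prove $\|\Sigma\|\le\delta/2$.

Let $\pi_+$ be the single message obtained by raising $\omega$ to the level
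$y+\eps$. Both $\pi_\pm$ are even as vectors. They need not be ferromagnetic.
Put $\Delta=\pi_--\pi_+$, $\gamma_\pm=R\pi_\pm-\pi_\pm$ and $A_+=A_{\pi_+}$.
Lemma~\ref{l:nested}(c) and Eq.~(\ref{resid}) give
\[
\|\Delta\|+\|\gamma_+\|+\|\pi_+-\pi^*\|\le C\sqrt\eps,\qquad
\|\gamma_-\|\le C\eps .
\]
Thus $(\gamma_-,\Delta)=O(\eps^{3/2})$.

The same estimate holds for $\gamma_+$. Write
$\cE_x[X]=x^{-1}\log\E e^{xX}$. If $b$ is $\pi_+$ or $R\pi_+$, then $\omega$
can be eliminated last, so that
\[
L(\Delta*b)=(\cE_y-\cE_{y+\eps})[L(a_\omega*b)].
\]
The functional on the right is $C\eps$-Lipschitz in the supremum norm. Its two
arguments differ by at most $C\|\gamma_+\|$. So
$(\gamma_+,\Delta)=O(\eps^{3/2})$. Put
$i_\ell=(\Delta,A_+^\ell\Delta)/\eps$. Equation~(\ref{star}) with
$\pi_0=\pi_+$ and $\pi_1=\pi_-$ now gives
\begin{equation}\label{soft}
i_0-k\,i_1\le C\sqrt\eps .
\end{equation}

We next evaluate $i_\ell$. Let $X(\omega,\omega')$ be the value of a path of
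$\ell$ sites with side inputs $\pi_+$ and with $a_\omega$, $\bar a_{\omega'}$
at its ends. Its oscillation is bounded uniformly in $\ell$. The derivative
$\partial_x\cE_x$ is $x^{-2}$ times the relative entropy of the tilted law.
Expand the four terms of $(\Delta,A_+^\ell\Delta)$ around $x=y+\eps$. The
result is
\[
i_\ell=x^{-2}I+O(\eps),
\]
where $I$ is the mutual information of $\omega$ and $\omega'$ under the tilt
$e^{xX}$.

Now $I$ is the least relative entropy with respect to a product law, attained
at the product of the marginals. For a bounded log-likelihood ratio, the
relative entropy is comparable with the variance of that ratio. So $x^{-2}I$
is comparable, uniformly in $x$ and $\ell$, with the squared $L^2$ distance
from $X$ to the functions $\phi(\omega)+\phi'(\omega')$. This squared distance
is
\[
\E\big(a_{\omega'}-\E a,\;A_+^\ell(a_\omega-\E a)\big)^2 .
\]
For $\ell=0$ it equals $\tr\Sigma^2$. In general it is at most
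$C\Lambda^{2\ell}+C_\ell\sqrt\eps$, because tree values are Lipschitz in the
side inputs.

Suppose that $\|\Sigma\|>\delta/2$. Then $i_0\ge c\delta^2$ for small $\eps$.
For even $\ell$, Jensen's inequality for the spectral measure gives
$i_\ell\ge i_0(i_1/i_0)^\ell$. With Eq.~(\ref{soft}) we obtain
\[
c\,\delta^2k^{-\ell}\le C\Lambda^{2\ell}+C_{\ell,\delta}\sqrt\eps .
\]
This fails if we take first $\ell$ large and then $\eps$ small, independently
of $y$. Step 2 is proved.

\medskip
Iterating Step 2 pushes all levels above $1-\eps$. Raising them to 1 moves a
message by $O(\sqrt\eps)$ and turns it into a constant field. As $\eps$ is
arbitrary and $\pi^*$ is even, $\pi^*=e_0$. But then $A=S^2$ and $Av=tv$, so
$\Lambda\ge t\ge k^{-1/2}$. This contradicts our assumption.
\end{proof}

\section{Generic bias $\rho$}
\label{sec:bias}

\subsection{Below the threshold}

Part (i) follows from the familiar second-moment comparison of a planted and
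an unplanted model \cite{MNS}. Let $k\rho^2<1$, and apply a random gauge
transformation, which does not change $Z$ at $h=0$. Relative to the unbiased
law, the couplings now have density $\sum_F\rho^{|F|}\prod_{e\in F}J_e$, where
$F$ runs over the subgraphs with all degrees even. Its second moment is
\[
\sum_F\rho^{2|F|}\le\exp\sum_{{\rm cycles}\ K}\rho^{2|K|}=e^{o(N)}
\]
with high probability over the graph. Indeed, there are at most
$Ndk^{\ell-1}$ cycles of length $\ell$, and for fixed $\ell$ their mean number
is bounded. Under the unbiased law, deviations of $\log Z$ of order $N$ are
exponentially rare. By the Cauchy--Schwarz inequality they are also rare under
the biased law. With Eq.~(\ref{null}) and continuity in $\rho$, this proves
(i).

\subsection{Divergence of the susceptibility}

Put $\rho_*=1/(k\Lambda)$. By Lemma~\ref{l:marginal}, $\rho_*\le\rf$.
Lemma~\ref{l:cavity} and Eq.~(\ref{small}) give, almost everywhere,
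\begin{gather}
0\le\limsup_n\E[B(\pi_n^e)-f_0]\le
W:=g-\partial_\tau g+C_1(\partial_\rho g+h^2),\label{W}\\
\partial_\rho g\ge0,\qquad
\partial_hg\le C\big(\sqrt{\partial_\rho g}+h\big).\label{burgers}
\end{gather}
As $g$ is Lipschitz, linear inequalities between its derivatives can be
integrated along almost every segment of a given direction, and by continuity
along all of them.

For $\rho\le\rho_*$ we have $0\le g\le h$, by (i) and because $f_N$ is even,
convex and 1-Lipschitz in $h$. So the integral of $W$ over $\tau\le1$,
$\rho\le\rho_*$ is $O(h)$. Take any sequence $h_j\downarrow0$ that avoids the
exceptional null set. Along a subsequence, $W\to0$ for almost every such
$(\tau,\rho)$.

Fix one of these points with $\rho<\rho_*$, and suppose that
$\xi=\liminf_j\partial_\rho g/h_j^2$ is finite. By Markov's inequality, along
a further subsequence there are deterministic laws $\pi_j$ with
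\[
\|\pi_j^o\|^2\le(C\xi+o(1))h_j^2,\qquad B(\pi_j^e)\to f_0,\qquad
\|R_{\rho,h_j}\pi_j-\pi_j\|=o(h_j).
\]
By Lemma~\ref{l:unique}, $\pi_j^e\to\pi^*$. Let $w$ be a weak limit of
$\pi_j^o/h_j$. Expand the odd part of the cavity equation in $\pi_j^o$ and
$e_{h_j}-e_0$, and take the scalar product with a fixed finite combination of
systems. Terms with two or more small factors are $O(h_j^2)$. Dividing by
$h_j$, we find
\begin{equation}
w=k\rho\,Aw+v' .
\end{equation}
Since $k\rho\Lambda<1$, Eq.~(\ref{visible}) gives
\[
\|w\|\ge(v,w)=\sum_{\ell\ge0}(k\rho)^\ell(v,A^\ell v')
\ge\frac{c}{\rho_*-\rho}.
\]
Hence $\xi\ge c(\rho_*-\rho)^{-2}$. Fatou's lemma yields, for almost every
$\tau\le1$ and all $\rho<\rho_*$,
\[
\liminf_j\frac{g(\tau,\rho,h_j)}{h_j^2}\ge\frac{c\,\rho}{\rho_*-\rho}.
\]
To reach $\tau=0$, integrate the inequality $W\ge0$:
\[
g(\tau,\rho-C_1\tau,h)+C_1h^2\le e^{\tau}\,[g(0,\rho,h)+C_1h^2].
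\]
Let $\tau\to0$. The sequence $h_j$ was arbitrary outside a null set and $g$ is
continuous, so
\begin{equation}\label{chi}
\liminf_{h\to0}\frac{g(0,\rho,h)}{h^2}\ge\frac{c\,\rho}{\rho_*-\rho}
\qquad(\rho<\rho_*).
\end{equation}

\subsection{Above the threshold}

An extra bias can replace the field, as it does in the SK model \cite{Pei}.
Let $\rho<\rho_*<\rho'$ and $\theta=(\rho'-\rho)/h$. Equation~(\ref{burgers})
gives $\partial_hg-\theta\,\partial_\rho g\le C/\theta+Ch$. Integrating along
the segment from $(\rho',0)$ to $(\rho,h)$,
\[
g(0,\rho',0)\ge g(0,\rho,h)-\frac{Ch^2}{\rho'-\rho_*}.
\]
By Eq.~(\ref{chi}), the right side is positive if $\rho$ is close to $\rho_*$
and $h$ is small. So $g(0,\rho',0)>0$ for every $\rho'>\rho_*$. Part (i) then
forces $\rho_*\ge\rf$, and we conclude that
\begin{equation}
\rho_*=\rf=\Lambda=1/\sqrt k .
\end{equation}
Since $g$ was an arbitrary subsequential limit, this proves (ii), and
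Eq.~(\ref{chi}) is (iii). \hfill$\square$

\section{Summary and discussion}
\label{sec:end}

For connectivity 3 and for all even connectivities, the spin glass phase ends
at $\rho=1/\sqrt k$ at every temperature $0<T\le T_c$. The reentrance of the
RS boundary is an artifact of that approximation. The table compares the
$T\to0$ limit of the boundary with the zero-temperature estimates of
Ref.~\cite{CKR}.

\begin{center}
\begin{tabular}{c|ccc}
connectivity & RS & 1RSB & exact, $T\to0$\\ \hline
3 & $3/4$ & $0.715$ & $0.7071$\\
4 & $2/3$ & -- & $0.5774$\\
6 & $8/15$ & -- & $0.4472$\\
large, even & $\sqrt{\pi/2k}$ & -- & $1/\sqrt k$
\end{tabular}
\end{center}

The analogue of Toulouse's identity is $\Lambda=1/\sqrt k$. By
Eq.~(\ref{visible}), the mean response across a path of $\ell$ sites in the
M\'ezard--Parisi solution, with the signs on the path gauged to $+1$, is of
order $k^{-\ell/2}$ throughout the spin glass phase. A bias multiplies it by
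$\rho^\ell$, and there are about $k^\ell$ such paths. The sum diverges at
$1/\sqrt k$ whatever the temperature.

This instability is a true transition. The free energy leaves its constant
value there, and by Lemma~\ref{l:cavity} it does so because the distribution
of cavity messages loses its up--down symmetry. Both signatures were used to
identify $\rf$ in Ref.~\cite{CKR}.

Three points remain open. First, we let $N\to\infty$ before $T\to0$. Our
constants depend on $T$, so (ii) is not proved for the ground-state energy
itself. Second, the order parameter that we control above $\rf$ is
$\|\pi^o\|$. We show that the magnetic susceptibility diverges, but we give no
lower bound on the spontaneous magnetization. Third, odd connectivities
$d\ge5$ are not covered, because the edges at a site cannot be split into two
equal groups in Lemma~\ref{l:four}.

\end{document}
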